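\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\pie}{\pi_1^{\text{\rm \'et}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Stratified bundles and Cartier operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a stratified bundle $E=(E_i)$ on a smooth projective variety, we place infinitely many of the $E_i$ in an irreducible family in which the bundles induced by representations of the \'etale fundamental group are dense (Theorem \ref{family}). The construction needs neither semistability nor a moduli space. The theorem of Hrushovski quoted in earlier proofs is proved directly, by taking the trace of a commutator. We obtain short proofs of Sun's theorem on representation spaces (Theorem \ref{sun}), and of the theorem of Esnault--Mehta and its relative version (Theorem \ref{relative}).
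\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth, geometrically connected projective variety over a perfect field $k$ of characteristic $p>0$, and let $F$ denote the absolute Frobenius. A stratified bundle on $X$ is a sequence $E=(E_i)_{i\ge0}$ of vector bundles with isomorphisms $F^*E_{i+1}\cong E_i$. Gieseker \cite{Gi} conjectured that all stratified bundles are trivial when $\pie(X_{\bar k})$ is trivial, and Esnault and Mehta \cite{EM} proved this. A relative version, for a morphism $Y\to X$, is due to Esnault--Srinivas \cite{ESr} and to Sun \cite{Su}. Sun derives both statements from a density theorem \cite[Theorem 3.7]{Su}: if the $E_i$ form an infinite set, then infinitely many of them lie on an irreducible closed subset of Simpson's representation space in which the bundles induced by representations are dense.

The method goes back to \cite{EM}. One takes the Zariski closure of a tail of the sequence $(E_i)$ in a moduli space, finds there a dense set of $F$-periodic bundles on reductions of $X$, and turns these into representations by the theorem of Lange--Stuhler. It has three substantial ingredients:
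\begin{itemize}
\item[(a)] the eventual semistability of the $E_i$, together with Langer's boundedness theorem for semistable sheaves \cite{La1};
\item[(b)] a quotient constructed by geometric invariant theory, which is either the moduli space of stable bundles, supplemented by a study of extensions \cite{EM,ESr}, or the representation space \cite{Su};
\item[(c)] Hrushovski's theorem that a dominant correspondence meets the graph of a high power of Frobenius \cite[Corollary 1.2]{H}. Its geometric proof by Varshavsky \cite{Va} uses alterations, the Grothendieck--Lefschetz trace formula and Deligne's purity theorem.
\end{itemize}
The recent extensions to normal varieties \cite{LZ,La2} follow the same method; see the introduction of \cite{La2}.

In this article we keep the outline of \cite{EM}, replace (a) by a one-paragraph argument, remove (b), and give an elementary proof of (c).

Section 2 contains the proof of (c) (Theorem \ref{hr}). If the intersection is empty, its equations generate the unit ideal. Cartier operators turn such an identity into an expression of an operator of trace $1$ as a sum of commutators, which is absurd. We obtain only the existence of intersection points, not an estimate for their number, but nothing more is needed. In Section 3 we show directly that the $E_i$ form a bounded family (Lemma \ref{bounded}). Frobenius pullback is then a correspondence on a Quot scheme, and Theorem \ref{hr} applies to it without passing to a quotient (Theorem \ref{family}). Sun's density theorem follows by mapping the resulting family to the representation space (Theorem \ref{sun}). That space and semistability occur only there, because the statement refers to them; we do not repeat the construction of the space. In Section 4 we deduce the theorem of Esnault--Mehta and its relative version from Theorem \ref{family} alone.

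Several devices are borrowed. The vanishing of traces in the absence of fixed points is Monsky's argument for the Lefschetz formula (\cite{Mo}, see also \cite[Lemma 5.3.1]{Ked}). Its form modulo $p$, and degree estimates like Lemma \ref{degree}, appear in Anderson's work \cite{An}. Lemma \ref{extend} is a variant of the strong $F$-regularity of regular rings \cite{HH}, and a reduction to separable correspondences is also made in \cite[\S5.1]{Sh}. For polynomial self-maps of affine space, Borisov and Sapir \cite{BS} gave a different elementary proof of (c); we know of no earlier elementary proof in general. The proof of global generation in Lemma \ref{bounded} follows Keeler \cite{Ke}. The idea of treating all stratified bundles at once, on a space that distinguishes isomorphism classes, is Sun's, and the use of semicontinuity in Section 4 comes from \cite{ESr}.

\section{Correspondences and Frobenius map}

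In this section $\F_q\subset\Fb$ is a finite field and $Q\ge q$ denotes a power of $q$. Let $B$ be a finitely generated $\F_q$-algebra with a fixed finite set of generators. For $g\in B$, let $\deg g\ge0$ be the least degree of a polynomial in the generators that represents $g$. The spaces $B_{\le d}=\{g\mid \deg g\le d\}$ have finite dimension over $\F_q$. An additive map $\varphi:B\to B$ is called \emph{$Q^{-1}$-linear} if $\varphi(h^Qg)=h\varphi(g)$ for all $g,h\in B$. Such a map is $\F_q$-linear.

Assume that $B$ is \'etale over a polynomial ring $\F_q[x_1,\dots,x_n]$. Then the monomials $x^\alpha$ with $0\le\alpha_i<Q$ form a basis of $B$ over the subring $B^Q$ of $Q$-th powers. The \emph{Cartier operators} are the $Q^{-1}$-linear maps $\Lambda_{Q,\alpha}$ defined by
$$g=\sum_\alpha\Lambda_{Q,\alpha}(g)^Q\,x^\alpha .$$
Note that $\Lambda_{Q,0}(1)=1$.

\begin{lem}\label{degree}
{\rm (1)} For every $Q^{-1}$-linear map $\varphi$ there is a constant $c_\varphi$ such that $\deg\varphi(g)\le(\deg g)/Q+c_\varphi$ for all $g$.

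{\rm (2)} There is an integer $c\ge1$ such that $\deg\Lambda_{Q,\alpha}(g)\le(\deg g)/Q+c$ for all $Q$, $\alpha$ and $g$.
\end{lem}

\begin{proof}
A monomial of degree at most $d$ in the generators has the form $h^Q\mu$, where $\deg h\le d/Q$ and $\mu$ is one of the finitely many monomials with all exponents less than $Q$. So (1) holds with $c_\varphi=\max_\mu\deg\varphi(\mu)$. Let $c'$ be such a constant for all the maps $\Lambda_{q,\beta}$. Writing $\alpha$ in base $q$ shows that $\Lambda_{q^e,\alpha}$ is a composite of $e$ of these maps. Since $1+q^{-1}+q^{-2}+\cdots\le2$, any $c\ge 2c'$ satisfies (2).
\end{proof}

In the next lemma it is essential that the constant $c+1$ does not depend on $M$.

\begin{lem}\label{extend}
Assume that $\bar B=B\otimes_{\F_q}\Fb$ is a domain. Let $M\subset B$ be a finite-dimensional subspace and $\ell:M\to\F_q$ a linear form. For all large $Q$, the form $\ell$ extends to a $Q^{-1}$-linear map $\varphi:B\to B$ with
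$$\deg\varphi(g)\le(\deg g)/Q+c+1\qquad(g\in B).$$
\end{lem}

\begin{proof}
Consider the multiplication map $\iota_Q:M\otimes_{\F_q}B^Q\to B$ of finite free $B^Q$-modules. Its fibres at the $\Fb$-points of $\Spec B^Q$ are the maps
$$M\otimes_{\F_q}\Fb\longrightarrow \bar B/\fm^{[Q]},$$
where $\fm\subset\bar B$ is a maximal ideal and $\fm^{[Q]}$ is generated by the $Q$-th powers of its elements. The set of $\fm$ for which this map is injective is open and increases with $Q$. Every $\fm$ belongs to one of these sets, because $\bigcap_Q\fm^{[Q]}=0$ by Krull's theorem. By quasi-compactness, some $\iota_{Q_0}$ is injective on all fibres, hence is a split injection. Therefore $\ell\otimes1$ extends to a $B^{Q_0}$-linear map $B\to B^{Q_0}$. Taking $Q_0$-th roots gives a $Q_0^{-1}$-linear map $\varphi_0:B\to B$ extending $\ell$.

For $Q>Q_0$ the map $\varphi=\Lambda_{Q/Q_0,0}\circ\varphi_0$ also extends $\ell$. By Lemma \ref{degree},
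$$\deg\varphi(g)\le(\deg g)/Q+c_{\varphi_0}Q_0/Q+c,$$
and the middle term is at most $1$ for large $Q$.
\end{proof}

For a variety over $\F_q$, let $\Fr_Q$ be the endomorphism that raises functions to the $Q$-th power.

\begin{thm}[Hrushovski]\label{hr}
Let $a,b:\Gamma\to Y$ be dominant morphisms of geometrically integral varieties over $\F_q$. For all large $Q$ there is a point $z\in\Gamma(\Fb)$ with $b(z)=\Fr_Q(a(z))$.
\end{thm}

\begin{proof}
\emph{Step 1: coordinates.} Let $K$ and $L$ be the function fields of $Y$ and $\Gamma$, and write $a,b:K\to L$ also for the two embeddings. Choose a transcendence basis $t=(t_1,\dots,t_m)$ of $L$ over $b(K)$, and let $L_0$ be the separable closure of $b(K)(t)$ in $L$. Then $L^{Q_0}\subset L_0$ for some $Q_0$. So, after shrinking $\Gamma$, there is a surjective morphism $\pi:\Gamma\to\Gamma_0$ onto a variety with function field $L_0$ such that $b=b_0\circ\pi$ and $\Fr_{Q_0}\circ\, a=a_0\circ\pi$ with $a_0,b_0$ dominant. A solution for $(a_0,b_0,Q)$ lifts to a solution for $(a,b,QQ_0)$. Thus we may assume $L=L_0$.

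Let $x=(x_1,\dots,x_n)$ be a separating transcendence basis of $K$ over $\F_q$. Shrinking $Y$ and then $\Gamma$, we may assume that $Y=\Spec A$ and $\Gamma=\Spec B$, with $A$ \'etale over $\F_q[x]$ and $B$ \'etale over $\F_q[b(x),t]$. Choose generators of $A$ that include the $x_i$, and generators of $B$ that include the $a(x_i)$. Let $c$ satisfy Lemma \ref{degree}(2) for both rings. Put $G=A_{\le 2(n+c)}$, fix a basis $(y_j)$ of $G$, and define the $\F_q$-linear map
$$u:A\to B,\qquad u(y)=b(y)-a(y)^Q.$$
As $G$ generates $A$, the required points are the common zeros of the $u(y_j)$. Suppose that there is none, so that the $u(y_j)$ generate the unit ideal. We shall reach a contradiction when $Q$ is large.

\emph{Step 2: a degree bound.} With $C=c+2n$, we claim that one can write
\begin{equation}\label{unit}
1=\sum_j g_j\,u(y_j),\qquad g_j\in B,\quad\deg g_j\le CQ.
\end{equation}
Let $J_d$ be the span of the products $g\,u(y)$ with $g\in B_{\le d}$ and $y\in G$. The monomials $b(x)^\alpha t^\gamma$ with exponents less than $Q$ form a basis of $B$ over $B^Q$. Let $\Theta:B\to B$ be the $Q^{-1}$-linear map with
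$$\Theta(b(x)^\alpha)=a(x)^\alpha,\qquad\Theta(b(x)^\alpha t^\gamma)=0\quad(\gamma\ne0).$$
For $y\in G$ write $x^\alpha y=\sum_\beta v_\beta^Qx^\beta$ in $A$. By Lemma \ref{degree} we have $\deg v_\beta\le n+2(n+c)/Q+c$, so $v_\beta\in G$. From
$$b(x)^\alpha u(y)=\sum_\beta b(v_\beta)^Qb(x)^\beta-a(y)^Qb(x)^\alpha$$
we see that $\Theta(b(x)^\alpha t^\gamma u(y))=0$ for $\gamma\neq0$, and that
$$\Theta(b(x)^\alpha u(y))=\sum_\beta b(v_\beta)a(x)^\beta-a(x^\alpha y)=\sum_\beta a(x)^\beta u(v_\beta)\in J_{nQ}.$$
Every $g\in B_{\le d}$ is a sum of terms $h^Qb(x)^\alpha t^\gamma$ with $\deg h\le d/Q+c$. Hence
$$\Theta(J_d)\subset J_{d/Q+c+nQ}.$$
Since $\Theta(1)=1$, the least $d$ with $1\in J_d$ satisfies $d\le d/Q+c+nQ$. Thus $d\le2(c+nQ)\le CQ$, which proves \eqref{unit}.

\emph{Step 3: the trace.} The following choices do not depend on $Q$. View $L$ as a $K$-vector space through $a$, and choose a linear form $\lambda:L\to K$ with $\lambda(1)=1$; thus $\lambda(a(y)g)=y\lambda(g)$. Define finite-dimensional $\F_q$-subspaces of $K$ by
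$$V=\lambda(B_{\le C+c+2}),\qquad W=GV,$$
where a product of subspaces means the span of the products. Then $1\in V\subset W\subset GW$. Choose a linear form $\ell:W\to\F_q$ with $\ell(1)=1$, and a nonzero $w\in B$ with $w\,b(GW)\subset B$.

Now take $Q$ so large that $w\,b(GW)\subset B_{\le Q}$ and that Lemma \ref{extend} applies to the form $w\,b(s)\mapsto\ell(s)$ on $M=w\,b(W)$. This form is well defined because $b$ is injective. Let $\varphi$ be the extension given by the lemma. For $s\in GW$ the element $g_jw\,b(s)$ has degree at most $(C+1)Q$, so its image under $\varphi$ has degree at most $C+c+2$. We therefore have $\F_q$-linear maps
$$T_j:GW\to V,\qquad T_j(s)=\lambda\varphi\bigl(g_jw\,b(s)\bigr).$$
Multiply \eqref{unit} by $w\,b(s)$ and apply $\lambda\varphi$. As $\lambda\varphi(a(y)^Qg)=y\,\lambda\varphi(g)$, we get
\begin{equation}\label{comm}
\ell(s)\cdot1=\sum_j\bigl(T_j(y_js)-y_jT_j(s)\bigr)\qquad(s\in W).
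\end{equation}
Every term here defines an endomorphism of $W$. The endomorphism $s\mapsto T_j(y_js)$ has image in $V$, so its trace is that of the composite $V\xrightarrow{y_j}W\xrightarrow{T_j}V$. This equals the trace of $W\xrightarrow{T_j}V\xrightarrow{y_j}W$. Hence the right side of \eqref{comm} has trace $0$. The left side has trace $\ell(1)=1$, a contradiction.
\end{proof}

\section{Stratified bundles and Quot schemes}

Let $X$ be a smooth, geometrically connected projective variety of dimension $d$ over a perfect field $k$ of characteristic $p>0$. Fix an algebraic closure $\bar k\supset\Fb$. By a theorem of Katz \cite[Theorem 1.3]{Gi}, the $\sO_X$-coherent $\mathcal D_X$-modules can be described as follows.

\begin{defn}
A \emph{stratified bundle} $E=(E_i)_{i\ge0}$ on $X$ is a sequence of vector bundles together with isomorphisms $F^*E_{i+1}\cong E_i$. It is \emph{trivial} if the $E_i$ have global frames that correspond to each other under these isomorphisms.
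\end{defn}

We use the standard facts on Castelnuovo--Mumford regularity and Quot schemes, as found in \cite[\S1.7, \S2.2]{HL}.

\begin{lem}\label{bounded}
Let $E$ be a stratified bundle of rank $r$, and let $\sO_X(1)$ be very ample. All $E_i$ have the Hilbert polynomial $P$ of $\sO_X^{\oplus r}$. There is an integer $m$ such that every $E_i(m)$ is globally generated and has no higher cohomology.
\end{lem}

\begin{proof}
We may assume $k=\bar k$. By the splitting principle, $\ch_j(E_i)=p^{je}\ch_j(E_{i+e})$ for all $e$. For $j>0$, the intersection numbers of the integral class $j!\ch_j(E_i)$ are thus divisible by every power of $p$, hence zero. Riemann--Roch gives the first assertion.

Let $\omega$ be the canonical bundle. Iterating the Cartier operator gives a surjection $F^i_*\omega\to\omega$. Tensoring with $E_i(d+1)$, we get a surjection
$$F^i_*\bigl(E_0\otimes\omega(p^i(d+1))\bigr)\longrightarrow E_i\otimes\omega(d+1).$$
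For large $i$ the source is $0$-regular, since $H^j(X,E_0\otimes\omega(p^i(d+1-j)))=0$ for $1\le j\le d$ by Serre vanishing. So the source is globally generated. The target is then a globally generated bundle of rank $r$, and $r+d$ general sections generate it. Thus all but finitely many $E_i$ are quotients of the fixed bundle $\omega^{-1}(-d-1)^{\oplus(r+d)}$ with Hilbert polynomial $P$. The Quot scheme of such quotients is of finite type, so a single $m$ works for all $i$.
\end{proof}

A vector bundle $V$ is called \emph{$F$-periodic} if $F^{e*}V\cong V$ for some $e>0$.

\begin{lem}[Lange--Stuhler, \cite{LS}]\label{ls}
An $F$-periodic bundle $V$ of rank $r$ on a connected variety $X'$ over $\Fb$ is associated to a continuous representation $\pie(X')\to\GL_r(\Fb)$ with finite image.
\end{lem}

\begin{proof}
Fix $\tau:F^{e*}V\cong V$ and put $q=p^e$. Consider the scheme of frames $v$ of $V$ with $\tau(F^{e*}v)=v$. If $\tau$ has matrix $A$ in a local trivialization, this scheme is given by $g\,(g^{(q)})^{-1}=A$, where $g\in\GL_r$ and $g^{(q)}$ is the matrix of $q$-th powers. It is locally a pullback of the Lang map, hence a finite \'etale $\GL_r(\F_q)$-torsor, and $V$ is the associated bundle.
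\end{proof}

A \emph{model} of $X$ is a smooth projective morphism $X_S\to S$ with geometrically connected fibres, where $S$ is the spectrum of a finitely generated subring of $k$ and $X=X_S\times_S\Spec k$. Models exist, and $S$ may be taken smooth over $\F_p$. Let $\eta:\Spec\bar k\to S$ be the natural geometric point. For an $S$-scheme $T$, a bundle $\sV$ on $X_T=X_S\times_ST$ and a geometric point $t$ of $T$, we write $\sV_t$ for the induced bundle on the fibre $X_t$. Absolute Frobenius commutes with all morphisms, so $(F^*\sV)_t=F^*(\sV_t)$. The closure of a set of geometric points means the closure of the set of their images.

\begin{thm}\label{family}
Let $E$ be a stratified bundle on $X$ and $X_S\to S$ a model. There are an integral variety $N$ over $\Fb$, a morphism $N\to S$ and a vector bundle $\sV$ on $X_N$ such that every nonempty open set $U\subset N$ contains
\begin{itemize}
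\item[(1)] for infinitely many $i$, a $\bar k$-point $t$ over $\eta$ with $\sV_t\cong E_i\otimes_k\bar k$;
\item[(2)] an $\Fb$-point $t$ such that $\sV_t$ is $F$-periodic.
\end{itemize}
\end{thm}

\begin{proof}
Choose a relatively very ample $\sO(1)$, take $P$ and $m$ from Lemma \ref{bounded}, and put $h=P(m)$. Call a vector bundle $V$ on a geometric fibre \emph{admissible} if it has Hilbert polynomial $P$ and $V(m)$ is globally generated without higher cohomology. This condition is open in families. Let $S'=S\otimes_{\F_p}\Fb$, and regard $\eta$ as a point of $S'$. Admissible bundles with a basis of $H^0(V(m))$ are represented by an open subscheme
$$H\subset\Quot_{X_{S'}/S'}\bigl(\sO(-m)^{\oplus h},P\bigr),$$
which is of finite type over $\Fb$. Let $\sV$ be the universal bundle on $X_H$.

Let $O_i\ne\emptyset$ be the set of all $t\in H(\bar k)$ over $\eta$ with $\sV_t\cong E_i\otimes_k\bar k$. The closures of the sets $\bigcup_{i\ge n}O_i$ in $H$ decrease with $n$, so they equal a fixed closed set $Z$ for all $n\ge n_0$. Let $N$ be an irreducible component of $Z$, with its reduced structure, and let $N^\circ\subset N$ be the complement of the other components. Every nonempty open subset of $N^\circ$ is open in $Z$, so it meets infinitely many $O_i$. This proves (1).

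Choose $i_1<i_2$ such that $O_{i_1}$ and $O_{i_2}$ meet $N^\circ$, and put $e=i_2-i_1$. Let $H'\subset H$ be the open set where $F^{e*}\sV$ is admissible. Over $H'$ the direct image of $(F^{e*}\sV)(m)$ is locally free of rank $h$ and commutes with base change; let $\Gamma$ be its frame bundle. We have two $S'$-morphisms
$$a,b:\Gamma\to H,$$
where $a$ is the projection and $b$ classifies $F^{e*}\sV$ with the tautological basis. For every geometric point $z$ of $\Gamma$,
\begin{equation}\label{step}
\sV_{b(z)}\cong F^{e*}\sV_{a(z)}.
\end{equation}
Since all bases are allowed, $b(a^{-1}(t))=O_i$ on $\bar k$-points for each $t\in O_{i+e}$.

The set $\bigcup_{i\ge n_0+e}O_i$ lies in $H'$ and is dense in $Z$. As $\Gamma$ is Zariski locally over $H'$ a product with $\GL_h$, the $\bar k$-points of $\Gamma$ above this set are dense in $a^{-1}(Z)$. Their image under $b$ is $\bigcup_{i\ge n_0}O_i$. Hence, if $Z_1,\dots,Z_l$ are the irreducible components of $Z$,
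$$Z=\overline{b(a^{-1}Z_1)}\cup\dots\cup\overline{b(a^{-1}Z_l)}.$$
The $l$ sets on the right are irreducible, so they are the $l$ components of $Z$ in some order. Now $b(a^{-1}N)$ contains $O_{i_1}$, which meets $N^\circ$. Its closure is therefore $N$. Thus $a$ and $b$ restrict to dominant morphisms from the integral variety $a^{-1}(N)$ to $N$.

Given $U$, let $\Gamma_U\subset a^{-1}(N)$ be the nonempty open set that both $a$ and $b$ map into $U$. Descend $a,b:\Gamma_U\to U$ to a finite field $\F_q$. Theorem \ref{hr} gives $Q$ and $z\in\Gamma_U(\Fb)$ with $b(z)=\Fr_Q(a(z))$. Put $z_\nu=\Fr_Q^\nu(z)$ and $t_\nu=a(z_\nu)$. Since $\Fr_Q$ commutes with $a$ and $b$, we have $b(z_\nu)=t_{\nu+1}$. So all $t_\nu$ lie over the same $\Fb$-point of $S'$, and on the corresponding fibre $\sV_{t_{\nu+1}}\cong F^{e*}\sV_{t_\nu}$ by \eqref{step}. Finally $t_\nu=t_0$ for some $\nu>0$, because $z$ is defined over a finite field. Hence $\sV_{t_0}$ is $F$-periodic, which proves (2).
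\end{proof}

We now put this in the form given by Sun. Let $\xi\in X(k)$, and take any model with a section $\xi_S$ extending $\xi$ and with a relatively ample $\sO(1)$. Let $P$ be the Hilbert polynomial of $\sO_X^{\oplus r}$. The \emph{representation space} $R=R(\sO_{X_S},\xi_S,P)$ of \cite{Si,Su} is the moduli scheme of pairs $(V,\beta)$ on the fibres of $X_S\to S$. Here $V$ is a Gieseker semistable sheaf with Hilbert polynomial $P$ whose Jordan--H\"older factors are locally free at the marked point, and $\beta$ is a frame of $V$ at that point. We use only that a family of such pairs over $T$ defines an $S$-morphism $T\to R$, compatibly with base change.

\begin{thm}[Sun, {\cite[Theorem 3.7]{Su}}]\label{sun}
Let $E$ be a stratified bundle of rank $r$ on $X$ such that the set $\Sigma(E)$ of isomorphism classes of the $E_i$ is infinite. There is an irreducible closed subset $\sN(E)_S\subset R$ with the following properties.
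\begin{itemize}
\item[(1)] Infinitely many $V\in\Sigma(E)$ have a frame $\beta$ with $(V,\beta)\in\sN(E)_S(k)$.
\item[(2)] The $\Fb$-points $(V,\beta)$ of $\sN(E)_S$ for which $V$ is a bundle on a fibre $X_{\bar s}$ associated to a representation $\pie(X_{\bar s},\xi_{\bar s})\to\GL_r(\Fb)$ are dense in $\sN(E)_S$.
\end{itemize}
\end{thm}

\begin{proof}
Take $N$ and $\sV$ from Theorem \ref{family}. Call a geometric point $t$ of $N$ \emph{good} if $\sV_t$ is semistable and each of its quotients with Hilbert polynomial $r'P/r$, $0<r'\le r$, is locally free at the marked point. The Jordan--H\"older factors of $\sV_t$ are then locally free there too, being kernels of surjections between sheaves that are locally free there.

The good points form an open set. Indeed, semistability is open \cite[Proposition 2.3.1]{HL}. The second condition fails exactly on the images of the closed subsets of the projective $N$-schemes $\Quot(\sV,r'P/r)$ where the fibre of the quotient at the marked point has dimension greater than $r'$.

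If $\sV_t$ is $F$-periodic, then $t$ is good. For by Lemma \ref{ls}, $\sV_t$ becomes trivial on a connected finite \'etale cover $X'\to X_t$, and by Riemann--Roch pullback multiplies Hilbert polynomials by the degree of the cover. Since $\sO_{X'}$ is stable, $\sO_{X'}^{\oplus r}$ is semistable and its quotients with the same reduced Hilbert polynomial are trivial bundles. So $\sV_t$ has Hilbert polynomial $P$ and satisfies both conditions.

We may therefore shrink $N$ so that all its points are good and $\sV$ has a frame $\beta$ along the marked section. Let $\sN(E)_S$ be the closure of the image of
$$N\times\GL_r\longrightarrow R,\qquad(t,g)\longmapsto(\sV_t,g\beta_t).$$
It is irreducible, and (2) follows from Theorem \ref{family}(2) and Lemma \ref{ls}. By Theorem \ref{family}(1), for infinitely many $i$ it contains $E_i\otimes_k\bar k$ with all its frames, and in particular with those defined over $k$. These $E_i$ fall into infinitely many isomorphism classes. Otherwise one bundle $V$ would occur infinitely often in the sequence. Then $V$ would be $F$-periodic and every $E_i$ would be an iterated Frobenius pullback of $V$, making $\Sigma(E)$ finite.
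\end{proof}

\section{An application to Gieseker's problem}

We keep the assumptions on $k$ and $X$. The following criterion is well known; compare \cite{ESr}.

\begin{lem}\label{sections}
A stratified bundle $E$ of rank $r$ on $X$ is trivial if $h^0(E_i)\ge r$ for infinitely many $i$.
\end{lem}

\begin{proof}
The pullback maps $H^0(E_{i+1})\to H^0(E_i)$ are injective and $p$-linear, and $k$ is perfect. So there is an $n$ such that, for $i\ge n$, these maps are bijective and $h^0(E_i)\ge r$. We claim that the evaluation map $H^0(E_i)\otimes_k\sO_X\to E_i$ is an isomorphism for $i\ge n$. To check this we may assume $k=\bar k$. A section of $E_i$ that vanishes at a closed point $x$ is, for every $j$, the pullback under $F^j$ of a section vanishing at $x$. It lies in $\fm_x^{p^j}E_i$ for all $j$, hence is zero. Thus evaluation is injective on every fibre, and it is bijective because $h^0(E_i)\ge r$. A basis of $H^0(E_n)$ now determines compatible frames of all the $E_i$.
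\end{proof}

\begin{thm}[Esnault--Mehta, \cite{EM}]
Let $\xi\in X(k)$. If $\pie(X_{\bar k},\xi)=\{1\}$, then every stratified bundle on $X$ is trivial.
\end{thm}

This is the case $f=\mathrm{id}_X$ of the next theorem.

\begin{thm}[{\cite{ESr}, \cite[Theorem 4.2]{Su}}]\label{relative}
Let $f:Y\to X$ be a morphism of smooth connected projective varieties over a perfect field $k$ of characteristic $p>0$. Let $\xi'\in Y(k)$ and $\xi=f(\xi')$, and suppose that
$$f_*:\pie(Y_{\bar k},\xi')\to\pie(X_{\bar k},\xi)$$
is the trivial homomorphism. Then $f^*E$ is trivial for every stratified bundle $E$ on $X$.
\end{thm}

\begin{proof}
Both varieties have rational points, so they are geometrically connected. Extend $f$ to a morphism of models $f_S:Y_S\to X_S$. For every geometric point $\bar s$ of $S$, Grothendieck's specialization map $\pie(Y_{\bar k})\to\pie(Y_{\bar s})$ is surjective, because $Y_S\to S$ is smooth and proper \cite[Expos\'e X, Corollaires 1.8 and 2.4]{SGA1}. Specialization is compatible with $f_S$, so $\pie(Y_{\bar s})\to\pie(X_{\bar s})$ is trivial as well.

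Let $E$ have rank $r$, and take $N$ and $\sV$ from Theorem \ref{family}. Whenever $t\in N(\Fb)$ and $\sV_t$ is $F$-periodic, Lemma \ref{ls} shows that $f_t^*\sV_t$ is trivial. Such points are dense in $N$, so by semicontinuity $h^0(Y_t,f_t^*\sV_t)\ge r$ at every geometric point $t$ of $N$. By Theorem \ref{family}(1), we get $h^0(Y,f^*E_i)\ge r$ for infinitely many $i$. Lemma \ref{sections}, applied on $Y$, shows that $f^*E$ is trivial.
\end{proof}

\end{document}
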